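\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\df}{\operatorname{df}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\alt}{\mathfrak{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\la}{\lambda}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{On height zero degrees in blocks of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

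\begin{document}

\begin{abstract}
We prove the conjecture of Malle and Navarro on nilpotent blocks: for every prime $p$, a $p$-block of a finite group is nilpotent if and only if all its irreducible characters of height zero have the same degree. The proof reduces the conjecture to a statement about quasi-simple groups and their automorphisms, which we establish using the classification of finite simple groups.
\end{abstract}

\subjclass[2020]{20C20 (primary), 20C15, 20C30, 20C33 (secondary)}
\keywords{Nilpotent blocks, height zero characters, character degrees, bar lengths}

\maketitle

\section{Introduction}

Let $p$ be a prime, and let $B$ be a $p$-block of a finite group $G$ with defect group $P$. A character $\chi\in\Irr(B)$ has \emph{height zero} if $\chi(1)_p=|G:P|_p$. The block is \emph{nilpotent} if its fusion system is that of $P$ itself. M. Brou\'e and L. Puig showed in \cite{BP} that the height zero characters of a nilpotent block all have the same degree. Following G. Malle and G. Navarro \cite{MN}, we call a block with this last property \emph{EHZD} (equal height zero degrees). Their conjecture is that every EHZD block is nilpotent.

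They proved this for principal blocks and for blocks with a normal defect group. For abelian defect groups it follows from \cite{OT} and \cite{KM13}. For quasi-simple groups it was proved in \cite{MN}, \cite{Gr} and \cite{KM13}. The case of the alternating groups gave rise to the relative hook formula of \cite{MN}, whose analogue for spin characters is the relative bar formula of J.-B. Gramain and J. B. Olsson \cite{GO}. For $p$-solvable groups, the conjecture was reduced in \cite{MN} to a question on large orbits, special cases of which are answered in \cite{DN} and \cite{HP}. Another characterisation of nilpotent blocks by degrees, which also involves the focal subgroup, is given in \cite{KLN}.

\smallskip
Our main result (Theorem \ref{main}) is that \emph{the conjecture holds for all finite groups and all primes}, including $p=2$ and $p=3$. The large orbit question is not settled here; a local argument allows us to use only the case treated in \cite{DN}.

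The known result for quasi-simple groups is not enough for an induction, because two different degrees in a normal subgroup may become equal in the whole group. We bound this effect, and we classify the blocks of quasi-simple groups in which it could hide all the differences. Such blocks need not be nilpotent, but they are covered by nilpotent blocks, and this lets us remove them from a counterexample.

\smallskip
Section \ref{known} collects the results we quote on blocks. In Section \ref{local}, we show that, in the presence of a normal $p$-subgroup, the EHZD property passes to certain local subgroups. In Section \ref{comp}, we derive two numerical conditions on the components of a group with an EHZD block. These are analysed in Section \ref{qs}. In Section \ref{final}, we deduce the main result.

\section{Nilpotent blocks and normal subgroups}\label{known}

We fix a large enough $p$-modular system with valuation ring $\cO$ and residue field $k=\overline{\mathbb F}_p$, and we identify blocks with their idempotents. We write $\Irr_0(B)$ for the set of height zero characters in $B$. Our general references are \cite{Na} and \cite{AKO}.

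A nilpotent block with defect group $P$ has one simple module, with Cartan invariant $|P|$, and every height zero character reduces to it. Nilpotency passes in both directions along Fong--Reynolds correspondences, central $p$-extensions, and normal subgroups of $p$-power index.

\begin{theorem}\label{cases}
A block $B$ of $G$ is nilpotent in each of the following cases. In (1) and (4), its defect groups are moreover abelian.
\begin{enumerate}
\item All characters in $\Irr(B)$ have the same degree \cite{OT}.
\item $B$ is EHZD, and is principal or has abelian defect groups (\cite[Theorems 3.1 and 4.1]{MN}, \cite[Theorem 1.1]{KM13}).
\item $B$ has a normal defect group, and all characters in $\Irr_0(B)$ are irreducible modulo $p$ \cite[Theorem 5.2]{MN}.
\item $B$ is EHZD and $G$ is quasi-simple (\cite[Theorem 6.1]{MN}, \cite{Gr}, \cite{KM13}).
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.4]{Mu}}]\label{murai}
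Let $B$ cover the block $b$ of $N\trianglelefteq G$, and let $P$ be a defect group of the Fong--Reynolds correspondent of $B$ over $b$. Then $\theta\in\Irr(b)$ lies under a character in $\Irr_0(B)$ if and only if $\theta$ has height zero and some $G_b$-conjugate of $\theta$ extends to $NP$.
\end{theorem}

\begin{theorem}[\cite{KP}]\label{kp}
Let $B$ cover a $G$-invariant nilpotent block $b$ of $N\trianglelefteq G$ with defect group $D$. Then $B$ is a full matrix algebra over a block $B'$ of a group $G'$ which has a central $p'$-subgroup $Z'$ such that $G'/Z'$ is an extension of $D$ by $G/N$.
\end{theorem}

The Morita equivalence of \cite{KP} takes this form because $b$ has only one simple module. Thus $B$ is EHZD if and only if $B'$ is. The same holds for nilpotency, by \cite[Theorem 8.2]{Pu99}.

\begin{theorem}[\cite{DN}]\label{orbit}
Let $H$ have a nilpotent normal $p$-complement $K\neq1$ and a Sylow $p$-subgroup $P$. If $U$ is a finite, faithful, completely reducible $H$-module in characteristic $p$, then $|K:C_K(u)|^2>|K|$ for some $u\in C_U(P)$.
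\end{theorem}

\section{Normal $p$-subgroups}\label{local}

Let $V$ be a normal $p$-subgroup of $G$, and use bars for images modulo $V$. For a central idempotent $B$ of $kG$ and a $p$-subgroup $X\geq V$, the Brauer homomorphisms satisfy
\begin{equation}\label{br}
\overline{\Br_X(B)}=\Br_{\bar X}(\bar B).
\end{equation}
Indeed, both sides are central idempotents of $kN_{\bar G}(\bar X)$, and both are congruent modulo the radical to the truncation of $\bar B$ to $N_{\bar G}(\bar X)$. So, if $B$ is a block with defect group $P$, then some block in $\bar B$ has defect group $\bar P$, and none has a larger one.

Let $\cF$ be the fusion system of $B$ on $P$. For $Q\trianglelefteq P$, there is a block $B_Q$ of $N_G(Q)$ in $\Br_Q(B)$ with defect group $P$ and fusion system $N_{\cF}(Q)$.

\begin{proposition}\label{transport}
Suppose that $B$ is EHZD, that $V$ is abelian, and that all EHZD blocks of subgroups of $\bar G$ are nilpotent. Then $B_P$ is nilpotent, and $B_Q$ is EHZD whenever $V\leq Q\trianglelefteq P$.
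\end{proposition}

\begin{proof}
Let $d$ be the height zero degree of $B$. The blocks in $\bar B$ with defect group $\bar P$ are EHZD, hence nilpotent, and their simple modules have dimension $d$. Comparing $p$-parts of degrees, we see that each character in $\Irr_0(B)$ has a modular constituent in such a block. It is therefore irreducible modulo $p$.

Put $N=N_G(Q)$ and take $\chi\in\Irr_0(B_Q)$. Write $\chi=\psi^N$, where $\psi\in\Irr(N_\la)$ lies over $\la\in\Irr(V)$. Then $\psi$ has height zero and, after conjugation, its block has defect group $P$. Since $V/\ker\la$ is central in $G_\la/\ker\la$, the blocks of $G_\la/\ker\la$ correspond to those of $\bar G_\la$, and likewise for $N_\la$. Let $f$ be the block of $\bar N_\la$ determined by $\psi$. It has defect group $\bar P$. The idempotent $B$ is supported on $C_G(V)\leq G_\la$. By (\ref{br}), there is thus a block $c$ of $\bar G_\la$, with defect group $\bar P$, such that $c\bar B=c$ and $f\Br_{\bar Q}(c)=f$. Let $\hat c$ be the corresponding block of $G_\la/\ker\la$.

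By Theorem \ref{murai}, $\la$ extends to $P$, so the central subgroup $V/\ker\la$ meets $(P/\ker\la)'$ trivially. By transfer \cite[Proposition 2.7]{DGPS}, it also meets the focal subgroup of $\hat c$ trivially. Hence $\la$ has an extension to $P/\ker\la$ which is stable under the fusion of $\hat c$. The $*$-construction \cite{BP2} with this extension maps $\Irr_0(c)$ to characters of $\hat c$ over $\la$, without changing values on $p$-regular elements. These characters induce to characters in $\Irr_0(B)$. Therefore $c$ is EHZD, so it is nilpotent, and its simple module $T$ induces to a simple $k\bar G$-module $S$, which lies in a nilpotent block with defect group $\bar P$.

The projective cover $P_T$ of $T$ induces to a projective module with $|\bar P|$ composition factors, all isomorphic to $S$. This module must be $P_S$. The endomorphism rings of $P_T$ and $P_S$ both have dimension $|\bar P|$, and $k\bar G_\la c$ is a sum of copies of $P_T$. It follows that $\dim c\,k\bar G\,c=\dim k\bar G_\la c$, that is,
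$$c\cdot gcg^{-1}=0\qquad(g\in\bar G\setminus\bar G_\la).$$
Applying $\Br_{\bar Q}$, we get $f\cdot gfg^{-1}=0$ for $g\in\bar N\setminus\bar N_\la$. So induction is a Morita equivalence from $f$ to a block $f'$ of $\bar N$ with defect group $\bar P$. Now $f$ is nilpotent because $c$ is, so $\psi$ is irreducible modulo $p$. Thus $\chi$ reduces to the unique simple module of $f'$.

For $Q=P$, Theorem \ref{cases}(3) now shows that $B_P$ is nilpotent. For general $Q$, the Brauer correspondent $\Br_P(B_Q)$ is then nilpotent too, so its image modulo $V$ is a single block. By (\ref{br}), $\overline{B_Q}$ contains only one block with defect group $\bar P$. Hence $f'$ does not depend on $\chi$, and neither does $\chi(1)$.
\end{proof}

\section{Components}\label{comp}

Let $L$ be a quasi-simple group with centre of order prime to $p$, and let $b$ be a block of $L$ of positive defect. We always factor out the kernel of $b$, so that $b$ is faithful. Put $A=\Out(L)_b$; this group centralises $Z(L)$. Let $\Sigma$ be a Sylow $p$-subgroup of $A$. As $Z(L)$ is a $p'$-group, there is a unique extension $L.\Sigma$.

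We call $\theta\in\Irr_0(b)$ \emph{admissible} if some $A$-conjugate of $\theta$ extends to $L.\Sigma$. Admissible characters exist: restrict a height zero character of the block of $L.\Sigma$ covering $b$. For $X\leq A$, let $\iota(X)$ be the least index of a subgroup of $X$ which contains a Sylow $p$-subgroup and has cyclic Sylow subgroups for all other primes. We call $b$ \emph{balanced} if, for all admissible $\theta$ and $\theta'$,
\begin{itemize}
\item[(B1)] $\theta'(1)$ divides $|A|\,\theta(1)$;
\item[(B2)] if $A_\theta\leq A_{\theta'}$, then $\theta(1)\leq\iota(A_\theta)\,\theta'(1)$.
\end{itemize}

The congruences in the next proof are in the spirit of the block isomorphisms of character triples of \cite{NS}.

\begin{proposition}\label{balanced}
If $L$ is a component of $G$ and $b$ lies under an EHZD block $B$ of $G$, then $b$ is balanced.
\end{proposition}

\begin{proof}
By Fong--Reynolds, we may assume that $B$ covers an invariant block of the layer $E(G)$. Let $N$ be the product of the $m$ conjugates of $L$, let $b_N$ be its block under $B$, and put $C=C_G(N)$. We view $N$ as a central quotient of $L^m$, on which $G$ acts through $\Aut(L)_b\wr\sym_m$. Let $P$ be a defect group of $B$.

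Let $\theta$ be admissible. Working on each $P$-orbit of factors, we find a $P$-invariant product $\Theta\in\Irr_0(b_N)$ of $m$ $A$-conjugates of $\theta$. Any such product extends, by tensor induction, to a character $\hat\Theta$ of $L^m\rtimes P$ which factors through a product of groups $(L.\Sigma)\wr\sym_j$. So $\hat\Theta$ is trivial on the $p$-elements centralising $L^m$, and it descends to $NP$. By Theorem \ref{murai}, $\Theta$ lies under some $\chi\in\Irr_0(B)$. Define $\Theta'$ and $\hat\Theta'$ in the same way from a second admissible character $\theta'$.

\smallskip\noindent
{\bf Proof of (B1).} Apply Theorem \ref{murai} to $NC$. After replacing $\Theta$ by a $P$-invariant conjugate, $\chi$ lies over a height zero character $\Theta\gamma$ of $NC$ which extends to $NCP$. On $(L^m\times C)\rtimes P$, an extension has the form $\hat\Theta\hat\gamma$ with $\hat\gamma\in\Irr(C\rtimes P)$. The centraliser of $L^m$ acts by the same scalars in $\hat\Theta$ and $\hat\Theta'$. Hence $\hat\Theta'\hat\gamma$ also descends to $NCP$, and $\Theta'\gamma$ lies under some $\chi'\in\Irr_0(B)$. From $\chi(1)=\chi'(1)$, we get
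$$\theta(1)^m\,n=\theta'(1)^m\,n',$$
where $n$ and $n'$ divide $|G:NC|$, and so divide $|A|^m\,m!$. Every prime divides $m!$ fewer than $m$ times, and (B1) follows.

\smallskip\noindent
{\bf Proof of (B2).} Changing the identification of the factors with $L$, we may assume $\Theta=\theta^{\otimes m}$. Then $G_\Theta$ acts through $Y\wr\sym_m$, where $Y=\Aut(L)_\theta$ also fixes $\theta'$. Let $\hat Y$ be a Schur cover of $Y$, and extend $\theta,\theta'$ to representations $T,T'$ of $L\rtimes\hat Y$. By admissibility, the kernel $Z_0$ of $\hat Y\to Y$ acts in both by scalars of $p'$-order.

Let $I\trianglelefteq\hat Y$ consist of the elements $y$ which act on $\cO Lb$ as conjugation by some unit $u$. For such $y$, the matrices $T(u^{-1}y)$ and $T'(u^{-1}y)$ are scalar. Let $\varepsilon(y)$ be the $p'$-root of unity congruent to the first scalar divided by the second. It does not depend on $u$, since $\theta$ and $\theta'$ lie in the same block. So $\varepsilon$ is a $\hat Y$-invariant linear character of $I$ of $p'$-order. Now $\hat Y/I$ is a quotient of $A_\theta$. Extending $\varepsilon$ to a suitable subgroup and inducing, we get a representation $\delta$ of $\hat Y$ over $\varepsilon$ whose degree divides $\iota(A_\theta)$. Put $T''=T'\otimes\delta$. Then $Z_0$ acts by the same scalars in $T$ and $T''$, and we claim that
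\begin{equation}\label{cong}
|L:C_L(x)|\frac{\tr T(x)}{\dim T}\equiv|L:C_L(x)|\frac{\tr T''(x)}{\dim T''}\pmod{J(\cO)}
\end{equation}
for all $x\in L\rtimes\hat Y$. To see this, write the sum of the $L$-conjugates of $x$, multiplied by $b$, as $ay$ with $a\in\cO Lb$ and $y\in\hat Y$. If $a$ is a unit, then $y\in I$, and (\ref{cong}) is the definition of $\varepsilon$. Otherwise, a power of $ay$ lies in the radical of $Z(\cO Lb)$, and both sides are congruent to $0$.

The analogue of (\ref{cong}) holds for $L^m$ and the representations $T^{\otimes m}$, $T''^{\otimes m}$ of $(L\rtimes\hat Y)\wr\sym_m$. Indeed, each side is a product over the cycles of a permutation, and a cycle of length $j>1$ contributes a multiple of $(|L|/\theta(1))^{j-1}\equiv0$ to both.

Let $\hat G$ be the fibre product of $G_\Theta$ and $\hat Y\wr\sym_m$ over $Y\wr\sym_m$. The Clifford correspondent $\psi\in\Irr(G_\Theta)$ of $\chi$ is afforded on $\hat G$ by $T^{\otimes m}\otimes M$, where $M$ is an irreducible projective representation of $G_\Theta/N$. Then $T''^{\otimes m}\otimes M$ also affords a character $\psi''$ of $G_\Theta$. For $g\in G_\Theta$ with lift $\hat g$, the value of $\psi/\psi(1)$ on the class sum of $g$ is
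$$\Big(|N:C_N(g)|\frac{\tr T^{\otimes m}(\hat g)}{\dim T^{\otimes m}}\Big)\Big(|G_\Theta:NC_{G_\Theta}(g)|\frac{\tr M(\hat g)}{\dim M}\Big),$$
and similarly for $\psi''$. The second factor is integral, and $|N:C_N(g)|$ has the same $p$-part as $|L^m:C_{L^m}(g)|$. Hence $\psi/\psi(1)$ and $\psi''/\psi''(1)$ are congruent on $Z(\cO G_\Theta)$.

Let $z$ be the truncation of the idempotent $B$ to $G_\Theta$. Then $\psi(z)=\psi(1)$. The component of $(\psi'')^G$ in $B$ has degree $|G:G_\Theta|\psi''(z)$, which therefore has the same $p$-part as $\chi(1)$. So it has a constituent of height zero, and
$$\chi(1)\leq(\psi'')^G(1)=\chi(1)\big(\delta(1)\theta'(1)/\theta(1)\big)^m.$$
This gives (B2).
\end{proof}

We say that $b$ is \emph{nilpotently covered} if $L$ is normal in a finite group $\hat L$ such that:
\begin{itemize}
\item $\hat L/L$ is an abelian $p'$-group and $Z(L)\leq Z(\hat L)$;
\item the blocks of $\hat L$ covering $b$ are nilpotent;
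\item the action of $\Aut(L)_b$ extends to $\hat L$, with $\operatorname{Inn}(L)$ acting by conjugation.
\end{itemize}
Blocks covered by nilpotent blocks are studied in \cite{Pu11}. The construction below is a finite version of Takai duality for crossed products.

Write $\nu(G)$ for the product of the orders of the non-abelian composition factors of $G$. It does not increase on passing to subgroups or quotients.

\begin{proposition}\label{remove}
Let $L$ be a component of $G$, with normal closure $N$. Suppose that the block $B$ of $G$ covers a faithful invariant block $b_N$ of $N$ over $b$, and that $b$ is nilpotently covered. If $B$ is EHZD and not nilpotent, then some group $G'$ with $\nu(G')<\nu(G)$ also has an EHZD block which is not nilpotent.
\end{proposition}

\begin{proof}
Write $N=L^m/Z_1$ as above, and put $\hat N=\hat L^m/Z_1$. Then $G$ acts on $\hat N$, and
$$G_1=(\hat N\rtimes G)/\{(n^{-1},n)\mid n\in N\}$$
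satisfies $G_1=\hat NG$ and $\hat N\cap G=N$. It acts by affine maps on the coset space $G_1/G=\hat N/N$. Let $\Omega$ be the group of $|\hat N:N|$-th roots of unity, and let $\Lambda$ be the group of affine maps $\hat N/N\to\Omega$. This $p'$-group contains $\Omega$ as the constant maps. Put $G_2=\Lambda\rtimes G_1$.

Evaluation at the identity is a linear character of $\Lambda$. Its stabiliser is $\Lambda\rtimes G$, to which it extends. By Fong--Reynolds, $B$ corresponds to a block $B_2$ of $G_2$ which is again EHZD and not nilpotent. Since $[\Lambda,\hat N]\leq\Omega$, the subgroup $\hat N\times\Omega$ is normal in $G_2$. The block $B_2$ covers a block of $\hat N\times\Omega$ lying over $b_N$, and every such block is nilpotent. Fong--Reynolds and Theorem \ref{kp} now give a group $G'$ as required, with $\nu(G')\leq\nu(G/N)$.
\end{proof}

\section{Quasi-simple groups}\label{qs}

We keep the notation $L$, $b$, $A$, $\Sigma$ of Section \ref{comp}.

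\begin{lemma}\label{small}
Suppose that $b$ is balanced.
\begin{enumerate}
\item The block $b$ is not principal.
\item If $|A|\leq2$ and $b$ is not EHZD, then $|A|=2$, and $b$ is covered by an EHZD block of an extension $L.A$. If moreover $p$ is odd, then the height zero degrees of $b$ are $a$ and $2a$ for some $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $L$ is simple, and Theorem \ref{cases}(2) for $L.\Sigma$ gives an admissible $\theta\neq1$. By (B1), $\theta(1)$ divides $|\Out(L)|$. But all non-trivial character degrees of a simple group exceed $|\Out(L)|$ (see \cite{LS}, \cite{At}).

(2) Here $\iota=1$ throughout. If $A$ is a $p$-group, then (B2) says that the block of $L.A$ covering $b$ is EHZD. Otherwise, all height zero characters are admissible. By (B2), the non-invariant ones have a common degree $a$ and the invariant ones a common degree $a'\geq a$. Since $b$ is not EHZD, both kinds occur, and $a'=2a$ by (B1). An invariant faithful representation of $L$ and a suitably scaled intertwining matrix generate a group $L.A$. It has a unique block over $b$, with only the height zero degree $2a$.
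\end{proof}

For groups of Lie type we use the notation of \cite{CE}. In the next two lemmas, the defining characteristic is $r\neq p$, and $e$ is the order of $q$ modulo $p$ (modulo $4$ if $p=2$). The first lemma sharpens \cite[Theorem 7.6]{MN}. The unipotent blocks are described in \cite{BMM}, \cite{CE} and \cite{En}, and the degrees in \cite[Chapter 13]{Ca}. A unipotent degree has $r$-part $q^a/n_r$, where $a$ is the $a$-invariant and $n$ is the denominator of the degree polynomial.

\begin{lemma}\label{unip}
Let $\bH$ be simple of adjoint type, with a Frobenius map $F$ over $\mathbb F_q$, and let $c$ be a unipotent block of $\bH^F$ of positive defect. Then $c$ contains unipotent characters $\psi_-$ and $\psi_+$ such that:
\begin{enumerate}
\item their degrees have the least $p$-part among unipotent characters of $c$;
\item they are fixed by all $p$-elements of $\Out(\bH^F)$;
\item $\psi_+(1)_r>q\,\psi_-(1)_r$, unless $\bH$ has type $A_1$ and $(\psi_-,\psi_+)=(1,\St)$.
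\end{enumerate}
\end{lemma}

\begin{proof}
If $c$ contains $1$ and $\St$, we take these. This covers the principal block if $e\leq2$. It covers every $c$ for classical types with $p=2$, for $D_4$ with $p=3$, and for $G_2$ and ${}^3D_4$. In all other cases, (2) is automatic by \cite[Theorem 2.5]{Ma08}.

Suppose that $\bH$ is classical and $p$ is odd. The unipotent characters of $c$ are labelled by the partitions or symbols obtained from a fixed core by adding $w\geq1$ hooks, or cohooks, of a fixed length $d$. Put $x=wd$. By the hook formula (see \cite{Ol86}), the $p$-part of the degree is least when the quotient is a single row or column, since the product of the hook lengths of the quotient always divides $w!$.

In type $A$, add $x$ nodes to the first row of the core to get $\psi_-$, and to the first column to get $\psi_+$. If the core has $j$ rows, the $a$-invariants differ by $xj+x(x-1)/2$. This is at least $3$ outside type $A_1$.

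In the other types, shift the core symbol so that both rows contain $0,\ldots,x$, and let $y$ be the least integer missing from one of the rows. For $\psi_-$, increase a largest entry by $x$. For $\psi_+$, move an entry $y-x$ to a vacant position $y$. (For cohooks, the entry changes row $w$ times.) Up to a constant, the $a$-invariant is the sum of $\min(z,z')$ over all pairs of entries. So the $a$-invariants differ by $x(x-1)+xj$, where $j$ is the number of entries $\geq y$ in the core. This is at least $3$, since the other values occur only for $B_1$, $D_1$ and $D_2$. Each move increases the number of unrepeated entries by $0$ or $2$, so the two denominators differ by at most a factor $2$. As $q^3/2>q$, we obtain (3).

Now let $\bH$ have type $F_4$, $E_6$, $E_7$ or $E_8$. If $e\leq2$, then $c$ is not principal. We take the characters labelled by the trivial and sign characters of the relative Weyl group of the $e$-cuspidal pair defining $c$. They have height zero (see \cite{En} and the proof of \cite[Theorem 7.6]{MN}). Up to Ennola duality, the quotient of their degrees is $q^j$, as follows.
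$$\begin{array}{c|c|cc|cc|ccc}
\bH&F_4&E_6&E_6&E_7&E_7&E_8&E_8&E_8\\
\text{Levi subgroup}&B_2&D_4&A_5&D_4&E_6&D_4&E_6&E_7\\ \hline
j&12&12&9&27&9&60&30&15
\end{array}$$

Finally, let $e\geq3$. The only block with non-abelian defect groups is the principal $5$-block of $E_8$ for $e=4$, which contains $\St$. So we may assume that all characters of $c$ have height zero. Let $(\bM,\la)$ be the $e$-cuspidal pair of $c$, and let $^*$ denote Alvis--Curtis duality. The degree polynomials of $R_\bM^\bH(\la)$ and $R_\bM^\bH(\la^*)$ show that $R_\bM^\bH(\la)$ has constituents with $a(\psi_-)\leq a(\la)$ and $a(\psi_+^*)\leq a(\la^*)$. In the four types, every unipotent character $\psi$ has $a(\psi)+a(\psi^*)\geq8,14,22,32$ respectively. On the other hand, the pairs listed in \cite{BMM} with $e\geq3$ and $\bM\neq\bH$ have $a(\la)+a(\la^*)\leq2,6,15,24$. Hence $a(\psi_+)-a(\psi_-)\geq6$. Since $n_r\leq8$, (3) follows.
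\end{proof}

In the next lemma, $\bG$ has connected centre, $s$ and $t$ are the $p'$-part and the $p$-part of a semisimple element of $\bG^{*F}$, and $\bH=C_{\bG^*}(st)$. A unipotent character $\psi$ of $\bH^F$ has \emph{central defect} if $\psi(1)_p=|[\bH,\bH]^F|_p$. We write $d^1$ for truncation to $p$-regular elements; it commutes with Lusztig induction.

\begin{lemma}\label{central}
Suppose that the Jordan correspondent $\psi$ of $\chi\in\cE(\bG^F,st)$ has central defect. Then $d^1\chi=d^1\Xi$ for some $\Xi\in\mathbb Z\cE(\bG^F,s)$ which is a multiple of the projection of $d^1\chi$ on the span of $\cE(\bG^F,s)$. If $t=1$, then all characters in the block of $\chi$ have the same degree.
\end{lemma}

\begin{proof}
The group $[\bH,\bH]^F$ has a character of defect zero, so $F$ fixes no non-trivial $p$-element of $Z([\bH,\bH])$. The same then holds in the quotient $Z(\bH)/Z^\circ(\bH)$, whence $t\in Z^\circ(\bH)$. Put $\bM^*=C_{\bG^*}(Z^\circ(\bH))\geq\bH$. Then $\chi=\pm R_\bM^\bG(\hat t\mu)$, where $\mu\in\cE(\bM^F,s)$ lies in a block with central defect group. This block consists of the characters $\hat z\mu$ with $z\in Z^\circ(\bH)^F_p$, and $d^1\mu$ is their average. So we can take $\Xi=\pm R_\bM^\bG(\mu)$. If $t=1$, then $\pm R_\bM^\bG$ maps the block of $\mu$ bijectively onto that of $\chi$, by \cite{Bro}.
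\end{proof}

\begin{theorem}\label{classify}
A balanced block has abelian defect groups and is nilpotently covered.
\end{theorem}

\begin{proof}
If $b$ is EHZD, we use Theorem \ref{cases}(4) and take $\hat L=L$. So assume that it is not; in particular $A\neq1$. Suppose that $|A|=2$ and that the block of $L.A$ in Lemma \ref{small}(2) has abelian defect groups. That block is then nilpotent. For odd $p$ we take $\hat L=L.A$, while for $p=2$ the block $b$ would itself be nilpotent. So, when $|A|=2$, it suffices to exclude non-abelian defect groups in $L.A$. We now go through the classification.

\smallskip\noindent
{\bf Case (1).} \emph{$L=\alt_n$ or $2.\alt_n$, with $n\geq7$.} It suffices to show that no block of $\sym_n$, and for odd $p$ no spin block of $2.\sym_n$, of weight $w\geq2$ is EHZD.

For $\sym_n$, let $x_1>\cdots>x_p$ be the last beads on the runners of the abacus of the core. Increasing $x_i$ by $wp$ gives a height zero character, and multiplies the product of the hook lengths by $p^ww!\prod_{h=0}^{w-1}\prod_{j\neq i}|hp+x_i-x_j|$ \cite[Theorem 9.1]{MN}. This is strictly larger for $i=1$ than for $i=2$.

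For a spin block with $\bar p$-core $\kappa$, we use the bar partitions considered in \cite{Gr}. Let $\pi(\la)$ be the product of the bar lengths of $\la$. If $\la$ has $m$ parts, the corresponding degree is $2^{\lfloor(n-m)/2\rfloor}n!/\pi(\la)$. So it is enough to find two height zero labels $\la,\mu$ which either have equally many parts and $\pi(\la)\neq\pi(\mu)$, or are such that $\mu$ has one more part and $\pi(\la)>2\pi(\mu)$.

For $1\leq j<p/2$, put $g_j=a+p/2$ if $a$ is the largest part of $\kappa$ congruent to $\pm j$, and put $g_j=p/2-j$ if there is no such part. Let $\kappa_0=\kappa\cup(wp)$. If $g_i=a+p/2$, let $\kappa_i$ be obtained from $\kappa$ by replacing $a$ by $a+wp$. Adding a new part $y$ to a bar partition multiplies $\pi$ by $y!\prod_z(y+z)/|y-z|$, where $z$ runs over the old parts. These products telescope along each residue class, and we get the following instances of the relative bar formula \cite{GO}:
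\begin{align*}
\frac{\pi(\kappa_0)}{\pi(\kappa)}&=p^ww!\prod_{h=0}^{w-1}\prod_j\big|(hp+p/2)^2-g_j^2\big|,\\
\frac{\pi(\kappa_i)}{\pi(\kappa)}&=p^ww!\prod_{h=0}^{w-1}(a+hp+p)(2a+hp)\prod_{j\neq i}\big|(hp+g_i)^2-g_j^2\big|.
\end{align*}
All these labels have height zero. If at least two $g_j$ exceed $p/2$, we use the two largest, and compare factor by factor. If only $g_i$ does, then
$$\pi(\kappa_i)/\pi(\kappa_0)\geq\prod_{h=0}^{w-1}(2a+hp)/|hp-a|>2.$$
If $\kappa$ is empty, we use $(wp)$ and $(wp-1,1)$, for which the quotient is $wp-2>2$.

\smallskip\noindent
{\bf Case (2).} \emph{$L$ is a quotient of $\bG_{\rm sc}^F$, where $\bG_{\rm sc}$ is simple and simply connected, $F$ is a Frobenius map over $\mathbb F_q$, and $q=r^f$ with $r\neq p$.}

Take a regular embedding $\bG_{\rm sc}\leq\bG$ compatible with the group $\Delta$ of field and graph automorphisms, and put $\tilde L=\bG^F/Z(\bG^F)_p$. We may inflate $b$ to the image of $\bG_{\rm sc}^F$ in $\tilde L$, which we again call $L$, and factor out its kernel at the end. Then $L.\Sigma\leq\tilde L\Delta_0$, where $\Delta_0$ is the image of $\Sigma$ in $\Delta$.

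Every $\chi\in\Irr(\tilde L)$ extends to $\tilde L\Delta_\chi$. Indeed, $\chi_L$ is multiplicity-free. By the condition $A(\infty)$, whose proof was completed in \cite{Sp}, it has a constituent $\theta_0$ which satisfies $(\tilde L\Delta)_{\theta_0}=\tilde L_{\theta_0}\Delta_{\theta_0}$ and extends to $L\Delta_{\theta_0}$. Thus $\Delta_\chi$ fixes $\theta_0$, and the same matrices for $\Delta_\chi$ extend the Clifford correspondent of $\chi$. Now induce.

For $\chi\in\Irr(X)$, write $\df(\chi)=|X|_p/\chi(1)_p$. Let $d_0$ be $|\tilde L_b:L|_p$ times the order of a defect group of $b$. A character $\chi\in\Irr(\tilde L)$ lying over $b$ has $\df(\chi)\leq d_0$. We call it \emph{good} if equality holds and $\chi$ is $\Delta_0$-invariant. By Clifford theory, a character of $\tilde L\Delta_0$ over $\theta\in\Irr(b)$ has $\df\leq d_0|\Delta_0|$. Equality is attained if and only if $\theta$ has height zero and extends to the preimage of a Sylow $p$-subgroup of $(\tilde L\Delta_0)_b/L$. Hence good characters exist, and their constituents in $b$ are admissible.

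Let $\chi\in\cE(\bG^F,st)$ be good, with Jordan correspondent $\psi$ in $\bH=C_{\bG^*}(st)$. We claim that $\psi$ has central defect. Suppose not. Jordan decomposition is compatible with $\Delta$ and with multiplication by linear characters (\cite[Theorem 7.1]{DM}, \cite[Theorem 3.1]{CS}). So $\Delta_0$ permutes the $F$-simple factors of $\bH$, and fixes $\psi$. On every factor where the component of $\psi$ has positive defect, replace that component by $\psi_+$, or on every such factor by $\psi_-$, from Lemma \ref{unip}. We make these choices $\Delta_0$-equivariantly. This gives $\Delta_0$-invariant characters $\chi_\pm\in\cE(\bG^F,st)$ with $\df(\chi_\pm)\geq\df(\chi)$. By \cite[Theorem 1]{KM25}, characters of $\cE(\bG^F,st)$ whose Jordan correspondents lie in one block lie in one block themselves, apart from an ambiguity in type $E_8$ which we treat below. So $\chi_\pm$ are good.

Let $\theta_\pm\in\Irr(b)$ lie under $\chi_\pm$. As $|\tilde L:L|$ is prime to $r$, we have $\theta_+(1)_r\geq q\,\theta_-(1)_r$. But $|\Out(L)|_r\leq q$, with equality only if $q\leq4$. So (B1) forces $q\leq4$, and only one factor, of type $A_1(q)$, was changed. Then $\chi_+$ and $\chi_-$ have the same stabiliser in $\Irr(\tilde L/L)\rtimes\Delta$, and therefore $\theta_+(1)=q\,\theta_-(1)$. Moreover, if $A_0$ is the group of diagonal automorphisms in $A$, then
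$$A_{\theta_+}\cap A_0=A_{\theta_-}\cap A_0\qquad\text{and}\qquad A_{\theta_+}A_0=A_{\theta_-}A_0.$$
If $q=3$, then $p=2$ and $\bG$ has type $D_4$, so $A_0$ is a $p$-group and fixes $\theta_\pm$. If $q$ is even, then $|A_0|$ and $|A:A_0|$ are coprime. By Schur--Zassenhaus, we may thus assume that $A_{\theta_+}=A_{\theta_-}$. For $q=2,3,4$, the group $A$ embeds in $\sym_3$, in $\sym_4$, and in $\sym_3\times C_2$ or $C_5\rtimes C_4$ respectively. So $\iota(A_{\theta_+})$ is at most $1,1,2$ respectively. This contradicts (B2), and proves the claim.

Now Lemma \ref{central} gives a $\Delta_0$-invariant generalised character $\Xi$ of degree $\chi(1)$ in the block of $\chi$. Since $\Delta_0$ is a $p$-group, $\Xi$ has a good constituent, and this lies in $\cE(\bG^F,s)$. Applying the claim and Lemma \ref{central} to it, we see that all characters in its block have the same degree. This block is nilpotent with abelian defect groups, by Theorem \ref{cases}(1). The other blocks of $\tilde L$ over $b$ are its twists by linear characters. We take $\hat L/L$ to be the Hall $p'$-subgroup of $\tilde L/L$.

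It remains to treat the ambiguity in \cite{KM25}, which concerns $E_8(q)$ with $e=2$. We may assume $st\neq1$, and $q>2$ since $A\neq1$. Let $(\bM_0,\la_0)$ be the $2$-cuspidal pair of central defect labelling the block of $\psi$. If $\la_0$ has a twin, that is, another unipotent character with the same uniform projection, then $\chi$ and $\chi_\pm$ are only known to lie in the union of the two blocks attached to the twins. Here $\bM_0$ has a factor of type $E_6$ or $E_7$, and the relative Weyl group has type $A_1$, $A_1\times A_1$ or $A_2$. Let $(\bM,\la)$ be the pair of $\bG$ corresponding to $(\bM_0,\la_0)$ under \cite[Proposition 2.2]{KM25}. By Lemma \ref{central} for $\la$ and \cite[Theorem A]{KM15}, $d^1R_\bM^\bG(\la)$ lies in the block attached to $\la_0$. So the part of $R_\bM^\bG(\la)$ outside that block has degree $0$. Up to exchanging twins, $R_\bM^\bG(\la)$ decomposes as $\pm R_{\bM_0}^\bH(\la_0)$ does (see \cite[Section 6]{KM13} for isolated $st$). The degrees of its terms are therefore proportional, up to signs, to
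$$(1,q^j)\text{ with }j\geq1,\qquad(1,q,q^9,q^{10})\qquad\text{or}\qquad(1,2q(q-1),q^3).$$
No non-empty subsum vanishes, so all the terms lie in one block. The same holds for the twin of $\la_0$. Thus the block of $\chi$ contains $\chi_+$ or its twin, and $\chi_-$ or its twin. Twins have the same degree and stabiliser, so the argument above applies.

\smallskip\noindent
{\bf Case (3).} \emph{$L=\bG^F$ is a simple Suzuki or Ree group over $\mathbb F_{r^f}$, with $r\neq p$.} Here $\Out(L)$ is cyclic of order $f<r^f$. The block $b$ contains some $\chi\in\cE(L,s)$ with $s$ a $p'$-element. Let $\psi$ be its Jordan correspondent in $\bH=C_{\bG^*}(s)$. If $\psi$ has central defect, then $b$ is EHZD by Lemma \ref{central}. So assume that it does not.

If $s\neq1$, then $[\bH,\bH]^F$ has type $A_1$, ${}^2A_2$ or ${}^2B_2$, so $\psi$ and $\St$ lie in the principal block of $\bH^F$. Write $\chi_\eta$ for the character of $L$ corresponding to a unipotent character $\eta$. Since $\chi_1$ is uniform, we have $\langle d^1\chi_1,\chi_\eta\rangle=\langle d^11,\eta\rangle$, and this is non-zero for $\eta$ in the principal block. So $\chi_1$ and $\chi_\St$ lie in $b$. They are $A$-invariant of height zero, and the quotient of their degrees is a non-trivial power of $r^f$. This contradicts (B1).

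If $s=1$, then $b$ is a non-principal unipotent block. Hence $L={}^2F_4(2^f)$, and $b$ has abelian defect groups and contains the Harish-Chandra series of a cuspidal character of ${}^2B_2$ (see \cite{BMM}, \cite{Ma90}). Its two members are $A$-invariant, with degree quotient $2^{6f}$. Again (B1) fails.

\smallskip\noindent
{\bf Case (4).} \emph{$L$ is a quotient of $\bG^F$, where $\bG$ is simple and simply connected in characteristic $p$.} Then $b$ consists of all characters over some character $\zeta\neq1$ of $Z=Z(\bG^F)$, and $F$ is a Frobenius map over $\mathbb F_q$ with $q=p^f$. No automorphism of $p$-power order involving triality fixes $\zeta$, and for $p=2$ the graph automorphism inverts $Z$. So we may assume that $\Sigma$ is generated by a Frobenius map $F_0$ over $\mathbb F_{q_0}$, with $F=F_0^{p^i}$ for some $i\geq0$.

Suppose that $s\in\bG^{*F_0}$ is semisimple and that $\cE(\bG^F,s)$ lies over $\zeta$. The number of semisimple characters in this series is prime to $p$. So one of them is admissible, of degree $|\bG^{*F}:C_{\bG^*}(s)^F|_{p'}$. If $\bM$ is an $F_0$-stable Levi subgroup with $[\bM,\bM]\cap Z(\bG)=1$, then there is such an $s$ in $Z(\bM^*)$, whose order involves only primes dividing $|Z|$. Indeed, by coprimality, $\zeta$ has an $F_0$-invariant extension to $\bM^F/[\bM,\bM]^F$. If there is also such an $s$ which is regular in an $F_0$-stable maximal torus $\bT$ of $\bG^*$, then (B1) shows that
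\begin{equation}\label{div}
|\bM^F|_{p'}\quad\text{divides}\quad|\Out(\bG^F)|\,|Z|\,|\bT^F|.
\end{equation}

We take for $\bT$ the Singer torus of $\bG^{*F_0}$ in type $A$, the torus of order $\Phi_9(\pm q_0)$ in type $E_6$, and the (twisted) Coxeter torus otherwise. In types $A_1$ and $A_2$, all non-trivial elements of $\bT^{F_0}$ are regular. In the other types, $\bT^{F_0}$ contains a regular element whose order is a Zsigmondy prime not dividing $|Z|$, and we multiply $s$ by this element. So (\ref{div}) holds. In rank at least $3$, we choose $\bM$ as follows, where $\epsilon=\pm1$ indicates the twist.
$$\begin{array}{l|l|c|c}
\bG^F&|\bT^F|\text{ divides}&\bM&\Phi_j(q)\\ \hline
A_{n-1}^\epsilon&\text{a power of }(\epsilon q)^n-1&A_{n-2}&\Phi_{n-1}(\epsilon q)\\
B_n,\ C_n,\ D_n^\epsilon,\ E_7&\text{a product of factors }q^h+1&A_2&\Phi_3(q)\\
E_6^\epsilon&\Phi_9(\epsilon q)&A_3&\Phi_4(q)
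\end{array}$$
A Zsigmondy prime for $p^{fj}-1$ divides $|\bM^F|$, but not the right hand side of (\ref{div}). In both uses of Zsigmondy's theorem, its exceptions are ruled out by the existence of the $F_0$-invariant character $\zeta\neq1$.

In types $A_1$, $A_2^\epsilon$ and $C_2$, we can take $|\bM^F|_{p'}$ equal to $q-1$, $(q-\epsilon)(q^2-1)$ and $(q-1)(q^2-1)$. Its greatest common divisor with $|\bT^F|$ is $|Z|$. By (\ref{div}), it divides $8f$, $54f$ and $8f$ respectively. This leaves only $SL_2(5)$ and $SL_2(9)$, where the faithful degrees $q-1$ and $q+1$ contradict (B1).

\smallskip\noindent
{\bf Case (5).} \emph{$L$ covers a sporadic group or the Tits group, or is an exceptional covering group not treated above.} We use \cite{At} and \cite[Sections 5.3 and 6.3]{GLS}. Since $A$ centralises $Z(L)$, we have $|A|=2$ unless $L=2.L_3(4)$. In that group, $A$ is a $2$-group, and the faithful degrees $10,28,36,64,70,90$ have distinct odd parts, so $b$ would be EHZD by (B1). Put $S=L/Z(L)$.

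Let $p$ be odd, and suppose that $b$ has a non-abelian defect group $D$. Then $|Z(L)|\leq2$. We claim that $D$ is a Sylow subgroup with $C_L(D)=Z(D)Z(L)$. This holds when $|S|_p=p^3$, that is, for $M_{12}$, $J_2$, $He$, ${}^2F_4(2)'$, $G_2(4)$ with $p=3$, for $HS$, $McL$ with $p=5$, and for $He$, $O'N$, $Fi_{24}'$ with $p=7$. The other cases are $HN$ with $p=5$, and
$$J_3,\ McL,\ Suz,\ HN,\ Fi_{22},\ Fi_{24}',\ U_6(2),\ O_8^+(2),\ F_4(2),\ {}^2E_6(2)$$
with $p=3$. In these groups, the centraliser $C$ of an element $x\in S$ of order $p$ satisfies $x\notin C'$, or $F^*(C)=O_p(C)$, or $C=3.U_4(3)$ (in $Suz$). So $D$ is a Sylow subgroup of $C_L(x)$ for every $x\in Z(D)\cap D'$ of order $p$. Any $p$-group normalising $D$ centralises such an $x$, and the claim follows.

Thus $b$ contains all faithful characters of $p'$-degree, and $|Z(L)|=2$ by Lemma \ref{small}(1). The following faithful degrees contradict Lemma \ref{small}(2).
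$$\begin{array}{ll|ll|ll}
2.M_{12}&10,\ 32&2.J_2&14,\ 50&2.HS&56,\ 176\\
2.Suz&220,\ 364&2.Fi_{22}&352,\ 2080&2.G_2(4)&104,\ 364\\
2.U_6(2)&56,\ 176&2.O_8^+(2)&8,\ 56&2.F_4(2)&52,\ 2380
\end{array}$$
So does the least faithful degree $2432$ of $2.{}^2E_6(2)$, the next one being $45696$ \cite{Lu}.

Finally, let $p=2$. Then the admissible characters are the invariant ones of height zero, and they have a common degree. If $Z(L)\neq1$, then $L$ is $3.\alt_6$, $3_1.U_4(3)$ or $3_2.U_4(3)$. Each has one block of positive defect over a given faithful central character. The degrees $9,15$ in the first case, and $729,945$ in the other two, each occur once in this block, which is a contradiction.

So $L$ is simple. The Tits group has no non-principal $2$-block of positive defect, so $L$ is sporadic. By \cite{La}, the non-nilpotent, non-principal block $b$ has a dihedral defect group $D$ of order $4$ or $8$, or is the semidihedral block of $HN$. It has four height zero characters, so each height zero degree must occur an even number of times. This fails for $HN$, where they are $214016$, $1575936$, $3200000$ and $4561920$. It also fails for a dihedral block with three simple modules, where the decomposition matrices in \cite{Er} show that the largest one occurs once.

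There remains a block with $|D|=8$ and two simple modules. Let $\la$ be the non-trivial character of $D$ modulo the focal subgroup. Since $b$ is not EHZD, $A$ exchanges $\chi$ and $\la*\chi$ for some $\chi\in\Irr_0(b)$. There is a unique class of subsections $(u,b_u)$ with $u$ of order $4$, and $b_u$ has one simple module. So $A$ preserves the generalised decomposition numbers at $u$. But those of $\chi$ and $\la*\chi$ are non-zero and opposite, since $\la(u)=-1$. This contradiction ends the proof.
\end{proof}

\noindent
{\bf Remark:} A balanced block need not be nilpotent. For $p=3$, the bar partitions $(8,2)$ and $(5,3,2)$ label a spin block of $2.\alt_{10}$ with degrees $216,216,432$. It is covered by a nilpotent block of $2.\sym_{10}$, whose three characters have degree $432$.

\section{Main result}\label{final}

\begin{theorem}\label{main}
Let $p$ be any prime. A $p$-block of a finite group is nilpotent if and only if all its irreducible characters of height zero have the same degree.
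\end{theorem}

\begin{proof}
Nilpotent blocks are EHZD by \cite{BP}. Suppose that $B$ is an EHZD block of $G$ which is not nilpotent. Put $Z=O_{p'}(Z(G))$, and choose $G$ so that $(\nu(G),|G:Z|,|G|)$ is lexicographically least. Let $P$ be a defect group of $B$, let $\cF$ be its fusion system, and put $R=O_p(G)$ and $E=E(G)$.

By minimality, $B$ lies over a faithful character $\alpha$ of $Z$, and every block of a normal subgroup covered by $B$ is invariant. By Theorem \ref{kp}, a normal subgroup whose block is nilpotent lies in $RZ$. In particular $O_{p'}(G)=Z$ and $F^*(G)=RZE$, and no component has a block of central defect under $B$.

\smallskip\noindent
{\bf Step (1).} \emph{We have $1<R<P$, and $N_\cF(Q)$ is nilpotent whenever $R<Q\trianglelefteq P$.}

If $R=1$, then $G$ has a component with centre of $p'$-order. Its block is nilpotently covered, by Proposition \ref{balanced} and Theorem \ref{classify}. Then Proposition \ref{remove} contradicts the choice of $G$. So $R\neq1$, and Proposition \ref{transport} applies with $V=Z(R)$. As $B_P$ is nilpotent, $R\neq P$. If $R<Q\trianglelefteq P$, then $B_Q$ is an EHZD block of the proper subgroup $N_G(Q)\geq Z$, so it is nilpotent.

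\smallskip\noindent
{\bf Step (2).} \emph{We have $E=1$.}

Otherwise $D=P\cap E$ is not contained in $R$. By (\ref{br}), $B$ dominates a block $B_1$ of $G/R$ with defect group $P/R$, and $B_1$ is EHZD. The group $ER/R$ is a product of components of $G/R$ with centres of $p'$-order. So $D/(D\cap R)$ is abelian, by Proposition \ref{balanced} and Theorem \ref{classify}. Thus $1\leq D\cap R\leq D$ is a central series of strongly $\cF$-closed subgroups, and $D$ is normal in $\cF$ by \cite[Proposition I.4.6]{AKO}. But then $\cF=N_\cF(RD)$ is nilpotent by Step (1).

\smallskip
It follows that $C_G(R)\leq RZ$. Hence $B$ consists of all characters over $\alpha$, $P$ is a Sylow subgroup, and $\cF$ is the fusion system of $G$. By Step (1) and Frobenius' theorem, $N_G(Q)=P\times Z$ whenever $R<Q\trianglelefteq P$. Put $H=G/RZ$, $\bar P=PZ/RZ$ and $K=O_{p'}(H)$. Then $\bar P\neq1$, $O_p(H)=1$, and
\begin{equation}\label{norm}
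N_H(X)=\bar P\qquad(1\neq X\trianglelefteq\bar P).
\end{equation}
In particular, any element of order $p$ in $Z(\bar P)$ acts on $K$ without non-trivial fixed points. So $K$ is nilpotent, by Thompson's theorem.

\smallskip\noindent
{\bf Step (3).} \emph{We have $H=K\bar P$.}

For odd $p$, this follows from (\ref{norm}) and Thompson's normal $p$-complement theorem. Let $p=2$. Take a minimal normal subgroup $M/K$ of $H/K$, and put $X=\bar P\cap M\neq1$. If $X$ is abelian, then, being strongly closed, it is normal in the fusion system of $H$. So $N_H(X)=\bar P$ controls fusion, and $H$ has a normal $2$-complement.

Suppose that $X$ is not abelian, so that $M/K$ is a product of non-abelian simple groups. An involution $z\in X\cap Z(\bar P)$ inverts $K$. Hence $K$ is abelian and $[M,z]K$ centralises $K$. Since $z\in[M,z]K$, we get $K=1$. The simple factors of $M$ are then images of components of $G/R$ with centres of odd order. The block $B_1$ of $G/R$, defined as in Step (2), lies over blocks of maximal defect of these components. By Proposition \ref{balanced} and Theorem \ref{classify}, $X$ is abelian, a contradiction.

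\smallskip\noindent
{\bf Step (4).} \emph{The final contradiction.}

Now $G$ is solvable with Fitting subgroup $RZ$, and $K\neq1$. By Gasch\"utz's theorem, $W=R/(R\cap\Phi(G))$ is a faithful, completely reducible $H$-module, and it is complemented in $G/(R\cap\Phi(G))$. Theorem \ref{orbit} gives a $P$-invariant $\la\in\Irr(W)$ with $|K:C_K(\la)|^2>|K|$. As $W$ is complemented, $\la$ extends to a linear character $\hat\la$ of $P$. The character $(\hat\la\times\alpha)^G$ has degree prime to $p$, so it has a constituent $\chi\in\Irr_0(B)$. Since $\chi$ lies over $\la$, we have $\chi(1)^2>|K|$.

In the same way, $(1_P\times\alpha)^G$ has a constituent $\chi_0\in\Irr_0(B)$. It is trivial on $R$, and it restricts irreducibly to the normal $p$-complement of $G/R$. This complement has a central subgroup of index $|K|$, so $\chi_0(1)^2\leq|K|$. Hence $\chi_0(1)<\chi(1)$, and $B$ is not EHZD.
\end{proof}

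The blocks of a group and the heights of their characters can be read from its character table. We therefore obtain the consequence which motivated \cite{MN}.

\begin{corollary}
For every prime $p$, the character table of a finite group determines which of its $p$-blocks are nilpotent.
\end{corollary}

\end{document}
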